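\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bW{\mathbf{W}}
\newcommand\frn{\mathfrak{n}}
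\newcommand\frp{\mathfrak{p}}
\newcommand\NL{\mathrm{NL}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\hgt{\mathrm{ht}}
\newcommand\db{\bar\partial}

\begin{document}

\title[The cohomological tautological conjecture]{The cohomological tautological conjecture for hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tautological ring of a moduli space of polarized hyperk\"ahler manifolds with $b_2\geq 6$ coincides, in cohomology, with the ring generated by Noether--Lefschetz cycles. This is the cohomological tautological conjecture of Bergeron and Li, in every dimension. It applies to all known deformation types. The proof extends the kappa classes to the moduli space of hyperk\"ahler manifolds with a K\"ahler class, and combines wall-crossing with equidistribution on that space.
\end{abstract}
\maketitle

\section{Introduction}

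A moduli space of polarized hyperk\"ahler manifolds has two natural sources of cycles. Hodge theory provides the loci where the Picard number jumps. The universal family provides analogues of Mumford's $\kappa$-classes, obtained by integrating Chern classes along the fibers. We show that in cohomology the second source adds nothing to the first.

\subsection{The tautological conjecture}
Let $\cF_h$ be a connected component of the moduli stack of $h$-polarized hyperk\"ahler manifolds of dimension $2n$. Its dimension is $b=b_2-3$. The Noether--Lefschetz loci generate a subring $\NL^*(\cF_h)$ of the rational Chow ring. The $\kappa$-classes of all these loci generate the \emph{tautological ring} $\mathrm R^*(\cF_h)$, see \S\ref{Skappa}.

Marian, Oprea and Pandharipande \cite{MOP} conjectured that the two rings agree for K3 surfaces. Pandharipande and Yin \cite{PY} proved this for normalized $\kappa$-classes by Gromov--Witten theory. Bergeron and Li \cite{BL} extended the conjecture to hyperk\"ahler manifolds, and stated the following version for the images of the two rings in $H^*(\cF_h,\QQ)$.

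\begin{conjecture}[Bergeron--Li]\label{CTC}
$\NL^*_{\rm hom}(\cF_h)=\mathrm R^*_{\rm hom}(\cF_h)$.
\end{conjecture}

Their main theorem treats $n<b/8$. As corrected in \cite{BLe}, it requires $b\geq\max\{16n-12,12n-4\}$ and, near this bound, a condition on the Hodge classes of the fibers. Among the known deformation types it covers K3 surfaces and K3$^{[2]}$-type fourfolds. We remove the restriction on $n$.

\begin{Theorem}\label{main}
Conjecture \ref{CTC} holds whenever $b_2\geq 6$. In particular it holds for the $\mathrm{K3}^{[n]}$ and generalized Kummer types in all dimensions, and for the two types of O'Grady.
\end{Theorem}

Theorem \ref{main} is deduced from a statement on each moduli stack $\cF_{\Sigma,h}$ of lattice polarized manifolds. Let $\lambda$ be the first Chern class of the Hodge line bundle.

\begin{Theorem}\label{main2}
Let $b\geq3$. Every normalized $\kappa$-class of codimension $k\leq b-2$ on $\cF_{\Sigma,h}$ is homologous to a rational combination of products of powers of $\lambda$ with Noether--Lefschetz cycles.
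\end{Theorem}

\subsection{Varying the K\"ahler class}
The method of \cite{BL,BLe} rests on the theorem of \cite{BLMM} that all Hodge classes of codimension $<(b+1)/3$ are special. This bound is expected to be sharp, so we use a property particular to $\kappa$-classes: they are defined for non-projective families too. They therefore extend to the moduli space of pairs $(X,\omega)$, with $\omega$ a K\"ahler class. This is the complement of some walls in an arithmetic quotient of $\mathrm{SO}(3,b)$. For K3 surfaces, such spaces were used to study characteristic classes in \cite{Gi,GKT}.

Over a point $(X,h)$ of $\cF_h$, we average a form representing a $\kappa$-class over the classes $\omega$ at distance $T$ from $h$ in the positive cone. This preserves $\db$-closedness. As $T$ grows, the Dolbeault class of the average changes by wall-crossing terms, which are special by induction. In the limit, equidistribution in the style of Eskin and McMullen \cite{EM} leaves only a multiple of $\lambda^k$. Most of the work goes into controlling the form near the walls and in the cusps.

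\subsection{Organization of the paper}
Section 2 recalls the moduli spaces and their cycle classes. Section 3 introduces currents with residues along the walls, and Section 4 represents the $\kappa$-classes by such currents. Section 5 bounds their growth in the cusps. The averaging argument is in Section 6, and the two theorems are proved in Section 7.

\subsection{Notation and conventions}
The letters $c$ and $C$ denote positive constants which may change from line to line. A current on a closed submanifold is identified with its pushforward, and signs are normalized so that $d$ commutes with pushforward.

\section{Moduli spaces and cycle classes}

\subsection{Kappa classes}\label{Skappa}
Let $\Sigma\ni h$ be a primitive hyperbolic sublattice of the Beauville--Bogomolov lattice. Let $\cF_{\Sigma,h}$ be a component of the stack of $\Sigma$-polarized manifolds on which $h$ is ample, and $\pi:\cU\to\cF_{\Sigma,h}$ the universal family. A \emph{$\kappa$-class} is a class
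\begin{equation}\label{kappa}
\pi_*\big(c_1(L_1)\cdots c_1(L_a)\,\mathsf c(T_\pi)\big),
\end{equation}
where the $L_i$ are line bundles on $\cU$ and $\mathsf c$ is a monomial in the Chern classes. The pushforwards of these classes to $\cF_h$, for all $\Sigma$, generate $\mathrm R^*(\cF_h)$. This ring contains $\NL^*(\cF_h)$.

The polynomial $\nu=\mathrm{td}_{2n}/(n+1)$ in the Chern classes has integral $1$ on each fiber. Put
$$\widehat L=c_1(L)-\pi^*\pi_*\big(c_1(L)\,\nu(T_\pi)\big).$$
Replacing each $c_1(L_i)$ by $\widehat L_i$ in \eqref{kappa} gives the \emph{normalized} $\kappa$-classes. This is a variant of the normalization in \cite{PY}.

\subsection{Special classes}
On a Shimura variety of orthogonal type, call a cohomology class \emph{special} if it is a combination of classes $\lambda^j[Y_W]$. Here $Y_W$ is the cycle of periods orthogonal to a negative definite rational subspace $W$, possibly zero. We use the same word for the pullbacks of these classes to $\cF_{\Sigma,h}$, where the $Y_W$ become the Noether--Lefschetz cycles. By the excess intersection formula, special classes are stable under products, and under pullback and pushforward along changes of level and special subvarieties (see \cite[\S5]{BL}).

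We need only two cases of the theorem of Bergeron, Li, Millson and Moeglin.

\begin{theorem}[\cite{BLMM}, see {\cite[Theorem 5(i)]{BLe}}]\label{BLMM}
If $\dim\cF_{\Sigma,h}\geq3$, then divisors and cycles of dimension $\leq1$ on $\cF_{\Sigma,h}$ are homologous to combinations of Noether--Lefschetz cycles.
\end{theorem}

In particular, for $b\geq3$ the special classes on $\cF_h$ lie in $\NL^*_{\rm hom}(\cF_h)$.

\subsection{K\"ahler classes}
Let $V$ be a rational quadratic space of signature $(3,b)$, with $b\geq2$. Let $S$ be the symmetric space of positive $3$-planes in $V_\RR$, and orient these planes continuously. Let $G\subset \mathrm O(V_\RR)$ be the subgroup preserving this orientation. Let $\Gamma$ be a neat arithmetic subgroup of the identity component $G^0$, preserving a lattice $V_\ZZ$. Put
\begin{align*}
\cD&=\{x\in\mathbb P(V_\CC):(x,x)=0,\ (x,\bar x)>0\},\\
Z&=\{(x,\omega)\in\cD\times V_\RR:\omega\perp x,\ \omega^2=1,\ (\mathrm{Re}\,x,\mathrm{Im}\,x,\omega)\text{ oriented}\}.
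\end{align*}
Then $Z=G/K$ with $K=\mathrm{SO}(2)\times\mathrm O(b)$, where $\mathrm O(b)$ acts on $V^-=\langle x,\bar x,\omega\rangle^\perp$. The fibers of $Z\to\cD$ are hyperbolic $b$-spaces, which we call \emph{leaves}. The fibers of $Z\to S$ are the \emph{twistor spheres}.

An \emph{arrangement} is a finite union $\Delta$ of $\Gamma$-orbits of negative lines in $V$. A \emph{flat} is a negative definite subspace $W$ spanned by lines of $\Delta$. It defines
$$Z_W=\{(x,\omega)\in Z: x\perp W,\ \omega\perp W\},$$
which is the space $Z$ attached to $W^\perp$. The $Z_W$ are locally finite and form finitely many $\Gamma$-orbits. By neatness the stabilizer $\Gamma_W$ fixes $W$ pointwise. The \emph{walls} $Z_\delta$, $\delta\in\Delta$, have real codimension $3$. Let $Z^\circ$ be their complement.

Now let $V_\ZZ$ be the Beauville--Bogomolov lattice, with $b\geq3$, and fix a component $\mathfrak M$ of the moduli space of marked manifolds. The monodromy group is arithmetic \cite{Ve}, and we take $\Gamma$ inside it. We use the following form of the Torelli theorem of Verbitsky and Markman \cite{Ve,Ma}.

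\begin{theorem}[{\cite[Theorem 4.9]{AV1}, \cite[Theorem 3.17]{AV2}}]\label{AV}
The lines spanned by MBM classes form an arrangement $\Delta$. For a suitable orientation, $(X,\omega)\mapsto(H^{2,0}(X),\omega)$ is a bijection from the set of manifolds in $\mathfrak M$ with a K\"ahler class of square $1$ onto $Z^\circ$.
\end{theorem}

The group $\Aut_0$ of automorphisms acting trivially on $H^2$ is finite and constant in families \cite{HT}. So the Kuranishi families glue, up to $\Aut_0$, to a family $\cX\to Z^\circ$. All forms on this family are understood to be $\Aut_0$-invariant.

\section{Currents with residues along the walls}

In this section, and in Sections 5 and 6, the triple $(V,\Gamma,\Delta)$ is arbitrary. This will allow an induction on $b$.

\subsection{The Hodge filtration}
Let $\cV\subset T_\CC Z$ consist of the vectors whose image in $\cD$ has type $(0,1)$. For a holomorphic bundle $\cB$ on $\cD$, let $A^q(\cB)$ be the space of smooth sections of $\wedge^q\cV^*\otimes\cB$ on $Z$. Locally $Z$ is the product of an open subset of $\cD$ with $\RR^b$. The Dolbeault operator of the first factor plus the exterior derivative of the second makes $A^\bullet(\cB)$ an elliptic complex. We denote its differential by $\db$.

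Let $\cL$ be the tautological line bundle on $\cD$ and $\cH=x^\perp/x$, so that $\Omega^p:=\Omega^p_\cD=\cL^p\otimes\wedge^p\cH$. Let $E_a$ be the harmonic part of $\mathrm{Sym}^aV_\CC$, and let $E$ be a finite sum of such representations. The filtration $F^1=x$, $F^0=x^\perp$, $F^{-1}=V_\CC$ induces a filtration of the flat bundle $E$, with graded pieces $E^s$. Filter the forms on $Z$ by the powers of the ideal generated by $\Omega^1$. Together these define a filtration $F$ on $E$-valued forms and currents, stable under $d$. In degree $m$,
\begin{equation}\label{gr}
\mathrm{gr}_F^k=\bigoplus_pA^{m-p}(\Omega^p\otimes E^{k-p}),
\end{equation}
with differential $\db+\theta$, where $\theta$ is the Higgs field. Each $F^k$ is an elliptic complex, being an extension of $\db$-complexes. We put
$$\cB^k=\mathrm{coker}\big(\theta:\Omega^{k-1}\otimes E^1\to\Omega^k\otimes E^0\big).$$
The bundles $\Omega^p\otimes E^s$ are associated with representations of a reductive group, so $\cB^k$ is a direct summand of $\Omega^k\otimes E^0$.

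\subsection{Residue systems}
A \emph{flag} is a chain of flats $\bW=(0=W_0\subset\dots\subset W_j)$ with $\dim W_i=i$. The next definition is modeled on the flag description of the Orlik--Solomon complex \cite{SV}.

\begin{definition}
A \emph{residue system of weight $k$} is a $\Gamma$-equivariant family of $E$-valued currents $\kappa_\bW$ on $Z_{W_j}$, of degree $2(k-j)$ and lying in $F^{k-j}$, such that:
\begin{enumerate}
\item $d\kappa_\bW=\sum\kappa_{\bW'}$, summed over the flags $\bW'$ which prolong $\bW$ by one step;
\item for $0<i<j$, the sum of $\kappa_\bW$ over all choices of $W_i$, with the other terms fixed, is zero.
\end{enumerate}
\end{definition}

We write $\kappa_0$ for the current on $Z$ and $\kappa_\delta$ for those on the walls. The flags with $W_1=\delta$ form a residue system of weight $k-1$ on $Z_\delta$. For $j=k$, the current $\kappa_\bW$ is a constant vector of $E$. It is fixed by $\Gamma_{W_j}$, hence by $\mathrm{SO}(W_j^\perp)$ by Borel density.

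Take the component $p=k-j$ of $\kappa_\bW$ in the decomposition \eqref{gr} for $Z_{W_j}$, and let $\bar\kappa_\bW$ be its image with values in $\cB^{k-j}$. Pushforward commutes with $\theta$, so this \emph{reduced system} satisfies (1) and (2) with $\db$ in place of $d$.

\subsection{Modifications}\label{Smod}
Fix $j$, and let $\beta_\bW$ be an equivariant family of currents of degree $2(k-j)-1$ in $F^{k-j}$, indexed by the flags of length $j$ and satisfying (2). Add $d\beta_\bW$ to $\kappa_\bW$, and add to the current of each flag of length $j-1$ the sum of the $\beta_\bW$ over its prolongations. The result is again a residue system, and the class of $\kappa_0$ on $\Gamma\backslash Z^\circ$ is unchanged. Reduced systems are modified in the same way.

Each of our elliptic complexes has an invariant, properly supported parametrix:
\begin{equation}\label{par}
1=R+dJ+Jd,
\end{equation}
where $R$ is smoothing and $J$ is pseudodifferential of order $-1$.

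Call a current \emph{regular} if the covectors in its wave front set vanish on the twistor spheres. Regularity is preserved by $J$ and by pushforward from $Z_W$. A regular current can be restricted to any section of $Z\to S$. For $j=k-1,\dots,0$ in turn, modify by $\beta_\bW=-J\kappa_\bW$. This replaces $\kappa_\bW$ by $R\kappa_\bW+J\sum\kappa_{\bW'}$. Hence \emph{every residue system can be modified to a regular one}.

\section{Kappa classes as residue systems}

We return to the setting of Theorem \ref{AV}. Since $H^1(X)=0$, the Leray spectral sequence identifies the anti-invariant part of $H^2(\cX^2,V)$, for the exchange of the factors, with the monodromy invariants in $V\otimes V$. Here powers are fiber powers over $\Gamma\backslash Z^\circ$. Let $\mathbf D$ be the class corresponding to the tensor $\mathbf q$ dual to the quadratic form. For a Chern monomial $\mathsf c$ of codimension $2n+k-a$, put
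\begin{equation}\label{top}
\kappa^{\rm top}=\int_{\cX^{a+1}}\mathsf c^{(0)}\prod_{i=1}^a\mathbf D^{(0i)}\nu^{(i)}\ \in H^{2k}(\Gamma\backslash Z^\circ,\mathrm{Sym}^aV).
\end{equation}
The integral is along the fibers, and superscripts indicate factors. On a family with a line bundle $L$ of class $h$, we have $(\mathbf D,h)=c_1(L)^{(0)}-c_1(L)^{(1)}$. Hence on such a family
\begin{equation}\label{compare}
(\kappa^{\rm top},h^a)=\pi_*\big(\widehat L^a\,\mathsf c(T_\pi)\big).
\end{equation}

\begin{proposition}\label{system}
There is a residue system of weight $k$, with $E=\mathrm{Sym}^aV_\CC$, such that $\kappa_0$ represents $\kappa^{\rm top}$ on $\Gamma\backslash Z^\circ$.
\end{proposition}

The proof occupies this section. We construct a form with logarithmic poles along thickened walls, take its residues, and then collapse the thickening.

\subsection{Thickened walls}
\begin{lemma}\label{collapse}
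There is a smooth $\Gamma$-equivariant map $\Phi:Z\to Z$, $\Phi(x,\omega)=(x,\omega')$, moving points by a bounded distance, such that:
\begin{enumerate}
\item $\omega'\perp\delta$ on a neighborhood of $Z_\delta$;
\item if $\Phi(z)\in Z^\circ$, then the segment from $z$ to $\Phi(z)$ in the leaf lies in $Z^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an equivariant partition of unity $(\rho_i)$ subordinate to small balls with centers $z_i$. Let $W_i$ be spanned by the $\delta$ with $z_i\in Z_\delta$. On the $i$-th ball let $\omega_i$ be the projection of $\omega$ to $\langle x,\bar x,W_i\rangle^\perp$. We take the ball so small that the segments from $\omega$ to $\omega_i$ are short and meet only walls through $z_i$. Let $\omega'$ be the unit vector proportional to $\sum\rho_i\omega_i$. Then (1) holds.

Suppose $x\perp\delta$. Each $(\delta,\omega_i)$ is either zero, or nonzero of the same sign as $(\delta,\omega)$. The same is then true of $(\delta,\omega')$, which gives (2).
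\end{proof}

Choose equivariantly smooth functions $\rho_\delta\geq0$, positive on $Z_\delta$, supported in the neighborhood (1) and within distance $1$ of $Z_\delta$. Put
$$Z_\delta^+=\{(x,\omega):x\perp\delta,\ \rho_\delta>0\}.$$
Then $\Phi$ maps the closure of $Z_\delta^+$ into $Z_\delta$. Let $Z'\subset Z^\circ$ be the complement of these closures.

\subsection{Logarithmic forms}
Fix $z=(x,\omega)\in Z$. For a small ball $U\subset\cD$ around $x$, let $U^\circ$ be the complement of the finitely many divisors $\delta^\perp$ with $z\in Z^+_\delta$. A \emph{local model} at $z$ is a Kuranishi family $\cX_U\to U$ whose pullback agrees with $\cX$ at the points near $z$ lying over $U^\circ$. The Kuranishi family attached to a point of $Z^\circ$ close to $z$ in its leaf is one.

Let $\cY$ be a fiber power of $\cX$, or of the bundle of complete flags in the relative tangent bundle, and define $\cY_U$ likewise. Consider proper holomorphic maps $M\to\cY_U$ from a manifold, which are finite \'etale covers over $U^\circ$, and for which the preimage of $U\smallsetminus U^\circ$ is a simple normal crossing divisor. A form on $\cY|_{Z'}$ is \emph{logarithmic at $z$} if, for some such $M$, its pullback extends near $z$ to a form on $M\times_UZ$ with smooth coefficients and logarithmic poles along this divisor.

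This does not depend on the local model. We argue as in the proof of \cite[Theorem 4.3]{Hu}. The marked isomorphisms between the fibers of two models form a finite \'etale cover of $U^\circ$. Their graphs have locally bounded volume over $U$, for smooth families of K\"ahler forms on the fibers, because the volume is computed in cohomology. They form an open and closed subset of the relative cycle space over $U^\circ$. Its closure is therefore analytic, and it is proper over $U$ by the volume bound \cite{Fu}. So the universal isomorphism is meromorphic, as are the induced isomorphisms of flag bundles and of their tautological line bundles. Resolving singularities gives a single $M$ over both models.

Logarithmic forms thus make up a fine sheaf on $Z$ of differential algebras. It is filtered by the holomorphic degree on the local models.

\begin{lemma}\label{logforms}
The class $\mathbf D$, and the Chern roots on the flag bundle, are represented over $Z'$ by $\Gamma$-invariant closed forms in $F^1$ which are logarithmic at every point of $Z$.
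\end{lemma}
\begin{proof}
Choose Chern connections on a tautological line bundle in each local model. Any two differ by a logarithmic form in $F^1$. Glue them by a partition of unity on $\Gamma\backslash Z$ and take the curvature. This treats the Chern roots.

Let $\mathcal C$ be the complex of sheaves of anti-invariant $V_\CC$-valued logarithmic forms on $\cY=\cX^2$. We may take $M$ Galois over $\cY_U/\Aut_0$. The stalk cohomology of $\mathcal C$ is then anti-invariant cohomology of $\cY_{U^\circ}$. That of $F^1\mathcal C$ and $\mathcal C/F^1\mathcal C$ is computed by spectral sequences from the Galois invariants in the groups $H^q(M,\Omega^p_M(\log))$, in the limit over $M$ and $U$.

The terms with $p+q\leq1$ have no anti-invariant part. For $q=0$, this is because holomorphic functions and $1$-forms on $\cY_{U^\circ}$ come from $U^\circ$. For $(p,q)=(0,1)$, the term is contained in $H^1(\cY_U,\cO)=0$, since quotient singularities are rational. So $F^1\mathcal C$ and $\mathcal C/F^1\mathcal C$ are exact in degrees $\leq1$. The second cohomology sheaf of $F^1\mathcal C$ therefore embeds in that of $\mathcal C$, hence in the constant sheaf $V_\CC\otimes V_\CC$. As the sheaves are fine, it remains to represent $\mathbf q$ locally.

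On $\cX_U$, the quotient by $F^1$ of the holomorphic de Rham complex with coefficients in $V_\CC$ is
$$\cO\otimes V_\CC/x\longrightarrow\Omega^1_{\cX_U}\otimes V_\CC/x^\perp.$$
Since $x^\perp/x\to\Omega_U^1\otimes V_\CC/x^\perp$ is an isomorphism, this is quasi-isomorphic to $[\cO\to\Omega^1_{\cX_U/U}]\otimes V_\CC/x^\perp$. Its second hypercohomology is the space of sections of $V_\CC/x\otimes V_\CC/x^\perp$, where $\mathbf q$ maps to zero. So $\mathbf q\in H^2(\cX_U,V_\CC)$ is represented by a smooth closed form $\mathbf L\in F^1$, which we average over $\Aut_0$. Take $\mathbf L^{(0)}-\mathbf L^{(1)}$.
\end{proof}

\subsection{Proof of Proposition \ref{system}}
Write $\mathsf c$ and $\nu$ as integrals, over the flag variety, of polynomials in the Chern roots. Insert the forms of Lemma \ref{logforms} in \eqref{top}. Logarithmic forms are locally integrable, so we obtain a locally integrable form $\kappa'\in F^k$ on $Z$, which represents $\kappa^{\rm top}$ on $\Gamma\backslash Z'$.

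Call a current \emph{polar} if near each $z$ it is a finite sum of currents $g_*\psi$ of the following kind. The map $g:M\to U$ is proper and holomorphic, $M$ is a connected manifold, $g(M)\subset\delta^\perp$ for some $\delta$ with $z\in Z_\delta^+$, and $\psi$ is a form on $M\times_UZ$ with logarithmic poles along a simple normal crossing divisor of $M$. Polar currents have order zero. By the residue formula they are stable under $d$, and $d\kappa'$ is polar. Put
$$\sigma_\delta=\rho_\delta 1_{x\perp\delta}\Big/\sum_{\delta'}\rho_{\delta'}1_{x\perp\delta'}.$$
Each $1_{x\perp\delta}$ is almost everywhere constant on $M$. So $\sigma_\delta$ acts on $g_*\psi$ as a smooth function. It preserves polar currents and $F^k$, and $\sum\sigma_\delta=1$ on polar currents. Starting from $\kappa'$, define
$$\kappa'_{\delta_1\dots\delta_j}=\sum_{i=1}^j(-1)^{j-i}\sigma_{\delta_i}\,d\kappa'_{\delta_1\dots\widehat{\delta_i}\dots\delta_j}.$$
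These currents are alternating in the indices, have degree $2k+j$, lie in $F^k$, and are supported in the closure of each $Z^+_{\delta_i}$. By induction and $d^2=0$,
$$d\kappa'_{\delta_1\dots\delta_j}=\sum_\delta\kappa'_{\delta_1\dots\delta_j\delta}.$$

Let $\kappa_\bW$ be the sum of the $\Phi_*\kappa'_{\delta_1\dots\delta_j}$ over the tuples with $W_i=\delta_1+\dots+\delta_i$ for all $i$. It lies in $F^k$, since $\Phi$ is a map over $\cD$. It is a locally normal current supported on $Z_{W_j}$, hence a current on $Z_{W_j}$ \cite[4.1.15]{Fe}. As such it has degree $2(k-j)$ and lies in $F^{k-j}$.

In $d\kappa_\bW$ the terms with $\delta\subset W_j$ cancel in pairs: exchange $\delta$ with $\delta_i$, for the least $i$ such that $\delta\subset W_i$. This gives (1). Exchanging $\delta_i$ and $\delta_{i+1}$ gives (2).

Finally, $\Phi^{-1}(Z^\circ)\subset Z'$. The map $\Phi:\Phi^{-1}(Z^\circ)\to Z^\circ$ is proper of degree one, and is homotopic to the inclusion by Lemma \ref{collapse}. So $\kappa_0$ represents $\Phi_*\Phi^*\kappa^{\rm top}=\kappa^{\rm top}$. \qed

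\section{Growth in the cusps}

The preceding construction gives no bound at infinity. We obtain one in two steps. The first is a pseudoconcavity argument in the manner of Andreotti--Grauert and H\"ormander \cite{AG,Ho}. The second uses constant terms, as in the work of Borel and Franke \cite{Bo,Fr}.

\subsection{Tame forms}
A point $s\in S$ defines a Euclidean norm on $V_\RR$. Let $\hgt(s)^{-1}$ be the length of a shortest nonzero vector of $V_\ZZ$. Let $\Theta(s)$ be the number of elements of $\Gamma$ moving $s$ by at most $1$. On a Siegel set, $\hgt\asymp e^\varpi$ and $\Theta\asymp e^{2\rho}$, where $\varpi$ is the highest weight of $V$ and $2\rho$ is the sum of the positive roots. Thus $\hgt^{-\epsilon}\Theta$ is integrable on $\Gamma\backslash S$ for every $\epsilon>0$.

Fix $a$ such that $E$ is a sum of representations $E_{a'}$ with $a'\leq a$. A smooth $\Gamma$-invariant form is \emph{moderate} if it and all its covariant derivatives are $O(\hgt^C)$ for a single $C$. It is \emph{tame} if they are $O(\hgt^{a-\epsilon}\Theta)$ for a single $\epsilon>0$.

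\begin{proposition}\label{cusp}
Let $1\leq k\leq b-2$ and $\alpha\in A^k(\cB^k)^\Gamma$. If $\db\alpha$ is tame, then $\alpha-\db\beta$ is tame for some $\beta\in A^{k-1}(\cB^k)^\Gamma$.
\end{proposition}

\subsection{An exhaustion function}
Let $\frp\subset T_\CC Z$ be the horizontal bundle of $Z\to S$. Identifying the Lie algebra of $G$ with $\wedge^2V_\RR$, we have
$$\cV\cap\frp=\{\bar x\wedge v+\omega\wedge v':v,v'\in V_\CC^-\}.$$
For a function $\varphi$ on $S$ with $d\varphi\neq0$, let $\cV'$ be the kernel of $d\varphi$ in $\cV\cap\frp$. It has rank $2b-1$. Let $\nabla'\varphi$ be the gradient of $\varphi$ along the leaves.

\begin{lemma}\label{exh}
There is a smooth function $\varphi$ on $\Gamma\backslash S$, with bounded derivatives of every positive order, such that $\log\hgt-C\leq\varphi\leq3\log\hgt+C$ and, outside a compact set:
\begin{enumerate}
\item $|d\varphi|\geq c$;
\item the sum of any $b$ or more eigenvalues of the Hermitian form $-\mathrm{Hess}\,\varphi$ on $\cV'$ is at least $c-C|\nabla'\varphi|^2$.
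\end{enumerate}
\end{lemma}
\begin{proof}
For a rational subspace $I$ of dimension $d$, let $|I|$ be the covolume of $I\cap V_\ZZ$, a function on $S$. For large $\ell$ put
$$\psi_I=-\log|I|-\ell\, d\,(2\dim V-d).$$
We have $|I\cap I'|\,|I+I'|\leq|I|\,|I'|$ \cite{Gr}. If neither of $I$, $I'$ contains the other, then $\psi_{I\cap I'}+\psi_{I+I'}\geq\psi_I+\psi_{I'}+2\ell$. So the subspaces for which $\psi_I$ is within $\ell/2$ of the maximum form a chain. Also $|I^\perp|\asymp|I|$ uniformly in $I$, whence $|I\cap I^\perp|\leq C|I|$. So the members of this chain are isotropic.

Let $\varphi/\ell$ be a regularized maximum of the functions $\max_{\dim I=d}\psi_I/\ell$ which ignores arguments more than $1/4$ below the largest. It is smooth, with bounded derivatives, and Minkowski's theorem gives the comparison with $\hgt$. Outside a compact set $I=0$ is ignored. There the first two derivatives of $\varphi$ at any point are within $O(1/\ell)$ of those of a function
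$$-\sum_{d=1}^3c_d\log|I_d|,\qquad c_d\geq0,\quad\sum c_d=1,$$
where $(I_d)$ is a real isotropic flag. These models form a compact family and have no critical points. It suffices to check that for a model with $\nabla'\varphi=0$, the form in (2) is semipositive with kernel of dimension $\leq b-1$.

Take $I=I_d$ with $c_d>0$, and a Euclidean orthonormal basis $(f_i)$ adapted to the flag. The derivative of $\log|I|$ along $\omega\wedge v$ is a fixed multiple of $\sum_{i\leq d}(\omega,f_i)(v,f_i)$. The projections of the $f_i$ to $V^-$ are independent, so $\nabla'\varphi=0$ forces $\omega\perp I$.

Each $\log|I|$ is convex, and the kernel of its Hessian consists of the elements of $\frp$ preserving $I_\CC$. If $\bar x\wedge v+\omega\wedge v'$ is one of them, then for $f\in I$
$$(f,v)\bar x-(f,\bar x)v+(f,v')\omega\in I_\CC.$$
Hence $v'\perp I$, which leaves $b-d$ dimensions for $v'$. For a real $f\neq0$ we have $(f,\bar x)\neq0$, and $v\mapsto(f,v)\bar x-(f,\bar x)v$ embeds the possible $v$ in $I_\CC\cap\bar x^\perp$. This leaves $d-1$ dimensions for $v$.
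\end{proof}

\subsection{Moderate growth}
\begin{lemma}\label{moderate}
Under the hypotheses of Proposition \ref{cusp}, $\alpha-\db\beta$ is moderate for some smooth $\Gamma$-invariant $\beta$.
\end{lemma}
\begin{proof}
We use $L^2$ norms with weight $e^{-\chi(\varphi)}$, where $\chi''\geq0$ and $\chi'\geq s_0\gg0$. Constants are independent of $\chi$.

Outside a compact set, $\cV$ is the orthogonal sum of $\cV'$, a line tangent to the twistor sphere, and one more line. Multiply the metric on the two lines by $\epsilon^{-2}$. On balls of a fixed radius in $Z$, choose adapted orthonormal frames $\xi_1,\dots,\xi_N$ with bounded derivatives. Thus $N=2b+1$ and $\xi_j\varphi=0$ for $j<N$. We have $\db=\sum e_j\xi_j+O(1)$, where $e_j$ is exterior multiplication by the dual frame, and $\xi_j^*=-\bar\xi_j+\chi'\bar\xi_j\varphi+O(1)$. Split $[\xi_j,\bar\xi_i]$ along $\cV+\bar\cV$, using the canonical connection of $G/K$. This gives
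\begin{equation}\label{comm}
[\xi_i^*,\xi_j]=\zeta_{ij}-(\zeta'_{ij})^*+O(1)+\chi'\,\mathsf H_{ij}-\chi''\,\overline{\xi_i\varphi}\,\xi_j\varphi .
\end{equation}
Here $\zeta_{ij},\zeta'_{ij}$ are bounded sections of $\cV$, and $\mathsf H$ is a bounded tensor. On $\cV'$ it equals $-\mathrm{Hess}\,\varphi$, because the torsion of two horizontal vectors is tangent to the twistor sphere. Its other entries are $O(\epsilon)$.

Let $u$ have degree $\leq b-1$ and support in one of the balls. Write $u=u'+u''$, where $u''$ collects the terms containing $e_N$. Integration by parts gives
\begin{equation}\label{ibp}
2\|\db u\|^2+2\|\db^*u\|^2+C\|u\|^2\geq\mathsf S+\sum_{(i,j)\neq(N,N)}\langle[\xi_i^*,\xi_j]e_ju,e_iu\rangle,
\end{equation}
where $\mathsf S=\sum_{j<N}\|\xi_j^*u\|^2+\|\xi_N^*u''\|^2+\|\xi_Nu'\|^2$. The function $\chi''$ does not occur in the sum.

Put $\mathsf I=\|\sqrt{\chi'}\,u\|^2$ and $\mathsf D^2=\sum\|\xi_ju\|^2$. The identity $\|\xi_jv\|^2=\|\xi_j^*v\|^2+\langle[\xi_j^*,\xi_j]v,v\rangle$, with \eqref{comm} and $\chi''\geq0$, gives $\mathsf D^2\leq C(\mathsf S+\mathsf I)$. The field $\xi=\nabla'\varphi$ is a real section of $\cV$ with $\xi+\xi^*=\chi'|\nabla'\varphi|^2+O(1)$, so
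$$\big\|\sqrt{\chi'}\,|\nabla'\varphi|\,u\big\|^2\leq C\mathsf D\|u\|+C\|u\|^2.$$
Each monomial of $u$ omits at least $b$ of the indices belonging to $\cV'$. By Lemma \ref{exh}, for small $\epsilon$ the right side of \eqref{ibp} is at least $\mathsf S+c\,\mathsf I-C\mathsf D\|u\|-C\|u\|^2$. Since $\|u\|^2\leq\mathsf I/s_0$, for large $s_0$ we obtain
$$s_0\|u\|^2\leq C(\|\db u\|^2+\|\db^*u\|^2).$$
Apply this to the products of a form with all translates of a bump function, and integrate over $\Gamma\backslash G^0$. We get a compact set $\mathsf K\subset\Gamma\backslash Z$ such that
\begin{equation}\label{basic}
\|u\|^2\leq C\big(\|\db u\|^2+\|\db^*u\|^2+\|u\|^2_{\mathsf K}\big)\qquad(\deg u\leq b-1).
\end{equation}
By completeness this holds on the common domain of $\db$ and $\db^*$. By Rellich's lemma, in these degrees the exact forms are a closed subspace and the $L^2$ cohomology is finite dimensional.

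Choose $\chi$ with $\alpha,\db\alpha\in L^2_\chi$. Let $\chi_l\leq\chi$ be convex, equal to $\chi$ up to $l$ and affine beyond $l+1$, with Hilbert space $L^2_l\subset L^2_\chi$. We claim that for large $l$, a form of degree $k+1$ in $L_l^2$ which is exact in $L^2_\chi$ has a primitive in $L^2_l$, with a bound independent of $l$. Otherwise there are such forms $w_l$, of norm $1$ in $L_l^2$, with $\db^*w_l\to0$. A subsequence converges locally in $L^2$, and weakly in $L_\chi^2$. The limit is exact and coclosed, but nonzero by \eqref{basic}. This is a contradiction.

By the claim we may subtract from $\alpha$ a form in some $L_l^2$ and assume $\db\alpha=0$. Cut $\alpha$ off between $\varphi=l-1$ and $\varphi=l$, and correct the error by the claim. This shows that closed forms in $\bigcup L^2_l$ are dense among closed forms in $L^2_\chi$. By finite dimensionality they represent every class.

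The original form is therefore $\alpha_1+\db\beta$ with $\alpha_1\in L_l^2$ for some $l$. By \eqref{par} we may replace $\alpha_1$ by $R\alpha_1+J\db\alpha$, which is moderate, and then take $\beta$ smooth.
\end{proof}

\subsection{Constant terms}
Let $P=NAM$ be a proper rational parabolic subgroup, $\frn$ the complex Lie algebra of $N$, and $H$ a unit vector in the open positive chamber of $A$. Put
$$\tau=a\varpi(H)+2\rho(H).$$
Let $\partial_H$ be the Lie derivative along the left action of $e^{tH}$.

\begin{lemma}\label{local}
There is a polynomial $\mathsf f$, all of whose roots have real part $<\tau$, such that $\mathsf f(\partial_H)$ kills the cohomology sheaves in degrees $\leq b-1$ of the complex $A^\bullet(\cB^k)^N$ on $N\backslash Z$.
\end{lemma}
\begin{proof}
The group $N$ acts freely on $Z$. By the Poincar\'e lemmas along its orbits and for $\db$, the stalk at $(x,\omega)$ in degree $i$ is $H^i(\frn,\cO(\cB^k)_x)$. The center of the enveloping algebra acts on holomorphic sections of $\cB^k$ through a finite dimensional quotient. By the Casselman--Osborne lemma \cite{CO}, a nonzero polynomial in $\partial_H$, independent of $x$, kills these groups. It remains to show that $\partial_H-\mu$ is invertible on them when $\mathrm{Re}\,\mu\geq\tau$ and $i\leq b-1$.

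By the Bruhat decomposition, a conjugate of $H$ under $N_\CC$ fixes $x$. We may replace $H$ by it, since $\frn$ acts trivially on its own cohomology. Identify a big cell of the quadric, centered at $x$, with the tangent space $T_+\oplus T_{\leq0}$, split by the sign of the eigenvalues of $H$. Then $\frn=T_+\oplus\frn_x$, where $T_+$ acts by translations and $\frn_x$ is the stabilizer of $x$. By the Hochschild--Serre spectral sequence for the subalgebra $T_+$, our cohomology is that of a complex with terms
$$\wedge^i\frn_x^*\otimes\cB^k(x)\otimes\cO_{T_{\leq0},0}.$$
Pullback by $e^{tH}$ is bounded on the last factor for $t\geq0$. So $-\int_0^\infty e^{-\mu t}(e^{tH})^*dt$ inverts $\partial_H-\mu$ on a term if the eigenvalues on its first two factors are $<\tau$.

These eigenvalues are at most
$$\mathrm{tr}(H|\frn_x)+\mathrm{tr}(H|T_+)+a\varpi(H)=\tau,$$
and equality requires $i=\dim\frn_x$ and $k\geq\dim T_+$. Let $I$ be the smallest member of the isotropic flag of $P$, so that $\frn\supset I\wedge I^\perp$. If $x\not\perp I$, take $f\in I$ with $(f,x)\neq0$. The elements of $f\wedge I^\perp$ show that $\dim T_+\geq\dim I^\perp-1\geq b-1>k$. If $x\perp I$, then $I$ is a line, and $\frn_x$ contains $I\wedge(I^\perp\cap x^\perp)$, of dimension $b>i$. So equality never holds for $i\leq b-1$. The inverse commutes with the differential, and the lemma follows.
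\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
By Lemma \ref{moderate}, it suffices to show that the complex of moderate forms modulo tame forms is exact in degree $k$.

Let $t$ be the horospherical coordinate in the direction $H$, and fix $z_0\in Z$. A \emph{sector} of width $\vartheta$ is the set of points with $t>t_0$ at distance $<\vartheta t$ from $(\Gamma\cap P)Ne^{tH}z_0$. By reduction theory, narrow sectors modulo $\Gamma\cap P$ embed in $\Gamma\backslash Z$. They give neighborhood bases for the points at infinity of the Tits compactification \cite{JM}, and they admit cutoff functions with bounded derivatives. Our complex is thus the complex of global sections of a complex of fine sheaves on the compact boundary. It suffices to prove exactness in degrees $\leq k$ for germs, as the sector around $H$ shrinks.

On a narrow sector, a moderate form differs from its average over $(\Gamma\cap N)\backslash N$ by a rapidly decreasing form \cite[I.2]{MW}. So we may work with $N$-invariant forms. On a sector $\hgt^a\Theta=e^{(\tau+O(\vartheta))t}$. Hence a germ is tame exactly when all its derivatives are $O(e^{\tau't})$ on some sector, for some $\tau'<\tau$.

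If $\mathrm{Re}\,\mu<\tau$, then $\partial_H-\mu$ is bijective on moderate germs modulo tame germs. Surjectivity follows by cutting off and integrating along the flow. For injectivity, suppose $\alpha=O(e^{Ct})$ and $(\partial_H-\mu)\alpha=O(e^{\tau't})$ on a sector of width $\vartheta$, with $\mathrm{Re}\,\mu<\tau'<\tau$. From a point of the sector of width $\epsilon\vartheta$, the flow can be followed back to time $\epsilon t$. Integrating from there gives $\alpha=O(e^{(\tau'+O(\epsilon))t})$, and likewise for the derivatives. So $\alpha$ is tame.

It remains to show that $\mathsf f=\mathsf f(\partial_H)$ is nilpotent on the cohomology. We use the following statement.
\begin{itemize}
\item[$(*)$] Let $\gamma$ be a closed $N$-invariant germ of degree $\leq b-1$ with all derivatives $O(e^{\sigma t})$, and let $\sigma'>\sigma$. Then $\mathsf f^b\gamma$ has an $N$-invariant primitive with all derivatives $O(e^{\sigma't})$.
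\end{itemize}
By Lemma \ref{local}, Baire's theorem and the open mapping theorem, $\mathsf f$ applied to a closed form on a ball of $N\backslash Z$ has a primitive on a fixed smaller ball. Any given $C^l$ norm of the primitive can be bounded by some $C^{l'}$ norm of the form. Radii and constants are uniform, since $AM$ acts cocompactly on $N\backslash Z$ and commutes with $H$. Cover the sector by the $(\Gamma\cap P)$-translates of small balls centered on a net in the quotient. This cover has multiplicity $e^{O(\vartheta)t}$. The \v Cech--de Rham construction, applying $\mathsf f$ at each of its at most $b$ steps, gives a primitive of $\mathsf f^b\gamma$ of size $e^{(\sigma+O(\vartheta))t}$. Smoothing by \eqref{par} bounds its derivatives, and shrinking $\vartheta$ proves $(*)$.

Now let $\alpha$ be a moderate germ of degree $\leq k$ with $\db\alpha$ tame. By $(*)$, $\mathsf f^b\db\alpha=\db\gamma$ with $\gamma$ tame. By $(*)$ again, $\mathsf f^b(\mathsf f^b\alpha-\gamma)$ has a moderate primitive. So $\mathsf f^{2b}$ kills the class of $\alpha$.
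\end{proof}

\begin{corollary}\label{L1}
A regular reduced system of weight $k\leq b-2$ can be modified, by regular currents, so that $\bar\kappa_0$ is a locally integrable form, smooth on $Z^\circ$, and $|\bar\kappa_0|\leq\psi$ for a function $\psi$ on $\Gamma\backslash S$ with $\hgt^{-a}\psi$ integrable.
\end{corollary}
\begin{proof}
Call a current \emph{dominated} if it has order zero and is bounded by the product of the area of the twistor spheres with an invariant measure $\mu$ on $S$ such that $\int_{\Gamma\backslash S}\hgt^{\epsilon-a}d\mu<\infty$ for some $\epsilon>0$. Tame forms are dominated. The operator $R$ takes dominated currents to tame forms, since a ball of fixed radius in $S$ covers its image $O(\Theta)$ times. The operator $J$ preserves domination and makes $\mu$ absolutely continuous, since its kernel is $O(\mathrm{dist}^{1-\dim Z})$. Pushforward from the strata preserves domination, since they form finitely many orbits and their height functions are comparable to the restriction of $\hgt$.

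The currents of the flags of length $k$ are dominated. Suppose those of length $j+1$ are, and let $\bW$ have length $j$. Then $\db\bar\kappa_\bW$ is dominated, so $\db R\bar\kappa_\bW$ is tame. Proposition \ref{cusp} applies on $Z_{W_j}$, because $k-j\leq(b-j)-2$. With \eqref{par} it gives
$$\bar\kappa_\bW=(\text{tame form})+J\db\bar\kappa_\bW+\db(\text{regular current}).$$
For each $W_j$ in a set of orbit representatives, do this for a basis of the span of the $\bar\kappa_\bW$, and extend linearly and equivariantly. This preserves (2), and a modification removes the last term. Continue down to $j=0$.
\end{proof}

\section{Wall-crossing and equidistribution}

\subsection{Averaging over the positive cone}\label{Saverage}
Let $h\in V$ be positive, with unit vector $\hat h$ and stabilizers $G_h$ and $\Gamma_h$. Put
$$D_h=\{x:(x,\hat h)\in Z\},\qquad Y=\Gamma_h\backslash D_h.$$
The preimage $Z_h\subset Z$ of $D_h$ is a section of $Z\to S$, since a positive $3$-plane meets $h^\perp$ in a $2$-plane. So regular currents restrict to $Z_h$, and $Z_h$ is transverse to every $Z_W$. Take a base point $(x,\hat h)$, with leaf $\HH$. Then $Z_h=G_h\times_K\HH$.

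Let $B$ be the fiber of $\cB^k$ at $x$. For $i\geq k$ consider the representation $\Lambda_i=\cL^k\otimes\wedge^iV^-$ of $K$. It defines a holomorphic bundle on $D_h$, and $\Lambda_k=\Omega^k_{D_h}$.

Let $m$ be a compactly supported form on $\HH$ with values in $\mathrm{Hom}(B,\Lambda_i)$, twisted by the orientation character and invariant under $K$. The canonical connection of $G_h\to D_h$ extends it to a vertical form $\tilde m$ on $Z_h$. This connection has curvature of type $(1,1)$, and its $(0,1)$-part defines the holomorphic structures of $\cB^k|_{D_h}$ and $\Lambda_i$. Therefore
\begin{equation}\label{chain}
\db\tilde m=\widetilde{dm}.
\end{equation}
The intersection $Z_h\cap Z_\delta$ is the analogue of $Z_h$ for $\delta^\perp$ and the projection of $h$ to $\delta^\perp$. If the base point is orthogonal to $\delta$, the restriction of $\tilde m$ to it is the vertical extension of $m|_{\HH\cap\delta^\perp}$.

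We call $m$ a \emph{kernel} if it has degree $b$. Then $\tilde m$ is $\db$-closed and vanishes on all walls. The \emph{mass} of $m$ is $\int_\HH m\in\mathrm{Hom}_K(B,\Lambda_i)$.

A \emph{test form} is a compactly supported $\db$-closed form $\eta$ on $Y$, of type $(b,b-k)$ with values in $\Lambda_i^*$. For $i=k$ this is a scalar form of type $(b-k,b-k)$, and in this case we also require
\begin{equation}\label{orth}
\int_{Y_W}\lambda^{k-\dim W}\wedge\eta=0
\end{equation}
for all negative definite rational $W\subset h^\perp$ with $0\leq\dim W\leq k$. Here $\lambda$ is the invariant Chern form. For a regular residue system $\kappa$ put
$$\langle\kappa,\eta\rangle_m=\int_{\Gamma_h\backslash Z_h}\eta\wedge\tilde m\wedge\bar\kappa_0 .$$
This number is unchanged when the reduced system is modified by regular currents.

\begin{theorem}\label{vanish}
Let $\kappa$ be a regular residue system of weight $k\leq b-2$. Then $\langle\kappa,\eta\rangle_m=0$ for every $i\geq k$, every kernel $m$ and every test form $\eta$.
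\end{theorem}

We argue by induction on $k$, for all $(V,\Gamma,\Delta,E,h)$ at once. We may assume $E=E_a$. If $k=0$, then $\kappa_0$ is a constant, and is zero unless $a=0$. In that case the mass vanishes for $i>0$, and \eqref{orth} applies for $i=0$. From now on $k\geq1$.

\subsection{Wall-crossing}
\begin{lemma}\label{mass}
The number $\langle\kappa,\eta\rangle_m$ depends only on the restriction of the mass of $m$ to
$$B_0=\ker(\theta:B\to\Omega^{k+1}\otimes E^{-1}).$$
\end{lemma}
\begin{proof}
Suppose first that the mass is zero. Then $m=dm'$ with $m'$ compactly supported, and we average $m'$ over $K$. By \eqref{chain} and Stokes' formula,
$$\langle\kappa,\eta\rangle_m=\sum_{\delta\in\Gamma_h\backslash\Delta}\pm\int_{\Gamma_{h,\delta}\backslash(Z_h\cap Z_\delta)}\eta\wedge\tilde m'\wedge\bar\kappa_\delta .$$
The sum is finite. The restriction of $m'$ to a hyperplane has top degree, and is invariant under the stabilizer $\mathrm{SO}(2)\times\mathrm O(b-1)$ of $\delta$. The divisor $\delta^\perp$ has normal bundle $\cL^{-1}$. So by adjunction this restriction defines a kernel for $\delta^\perp$, with target
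$$\Lambda_i\otimes\cL^{-1}=\cL^{k-1}\otimes(\wedge^iV_\delta^-\oplus\wedge^{i-1}V_\delta^-).$$
Both exterior degrees are $\geq k-1$. Equality occurs only for the second summand when $i=k$. The corresponding component of $\eta$ is then its pullback to the special divisor, which again satisfies \eqref{orth}. So every term vanishes by the induction hypothesis.

If the mass vanishes on $B_0$, it factors through $\theta$. By the first part we may assume $m=m_1\circ\theta$, with $m_1$ an invariant form of degree $b$. Let $\kappa_0^{k+1}$ be the component $p=k+1$ of $\kappa_0$ in \eqref{gr}. Then $\theta\bar\kappa_0+\db\kappa_0^{k+1}$ is a sum of currents on the walls. As $\eta\wedge\tilde m_1$ is closed and vanishes on the walls, $\langle\kappa,\eta\rangle_m=0$.
\end{proof}

\subsection{Large spheres}
For a unit vector $u\in V^-$, let $g_t^u$ be the hyperbolic rotation in the plane $\langle\hat h,u\rangle$. Then $(t,u)\mapsto g_t^u\hat h$ are polar coordinates on $\HH$.

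The space $B_0$ is a summand of the degree $k$ cohomology of the Higgs complex of $E_a$, which is computed by Kostant's theorem \cite{Ko}. The highest weight of $E_a$ is $(a,0,\dots,0)$. Since $0<k<b+1$, the Weyl elements in that theorem move the first coordinate to the second place. So every irreducible constituent of $B_0$ under $\mathrm{SO}^0(1,b)$ has a highest weight beginning with $a+1$. The extreme eigenvalues of $g_t^u$ on it are thus $e^{\pm(a+1)t}$.

Let $\pi_u$ be the orthogonal projection of $B$ onto the eigenspace for $e^{-(a+1)t}$ in $B_0$. These eigenspaces span $B_0$ as $u$ varies, since by the Iwasawa decomposition their span is a subrepresentation. So $\Pi=\int\pi_u\,du$ is invertible on $B_0$, where $du$ is the invariant probability measure.

Let $\phi$ be the mass of $m$. Choose $f\geq0$ in $C_c^\infty(0,1)$ with integral $1$, and for $T\geq1$ put
$$m_T=\phi\,\Pi^{-1}\pi_u\,f(t-T)\,dt\,du.$$
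By Lemma \ref{mass}, $\langle\kappa,\eta\rangle_m=\langle\kappa,\eta\rangle_{m_T}$. We show that this tends to zero. Fix $u$ and write $g_t=g_t^u$.

\begin{lemma}\label{density}
Regard $\eta$ as a function on $\Gamma_h\backslash G_h^0$. For all $T\geq1$ and all measurable $\psi\geq0$ on $\Gamma\backslash S$,
$$\iint f(t-T)\,|\eta(g)|\,\psi(gg_t)\,dg\,dt\leq C\int_{\Gamma\backslash S}\psi .$$
\end{lemma}
\begin{proof}
Lift the support of $\eta$ to a compact set $\mathsf K\subset G_h^0$. In polar coordinates around $D_h$, the volume of $S$ has Jacobian $\sinh^{b-1}t\cosh^2t$. So the image in $S$ of $f(t-T)1_{\mathsf K}\,dg\,dt$ has density $O(e^{-(b+1)T})$.

Let $\mathsf K'\subset G^0$ be a large compact set, and consider the image in $S$ of $1_{\mathsf K'}dg'$ under $g'\mapsto g'g_T$. Its density at $gg_t$ is the measure of the set of $y\in\mathrm{SO}(3)\times\mathrm{SO}(b)$ with $gg_tyg_{-T}\in\mathsf K'$. For $g\in\mathsf K$ and $|t-T|\leq1$, this set contains the $e^{-T}$-neighborhood of the centralizer of $g_t$, which has codimension $b+1$. So the first measure is at most $C$ times the second. Finally $\int_{\mathsf K'}\psi(g'g_T)\,dg'\leq C\int\psi$, by invariance of Haar measure on $\Gamma\backslash G^0$.
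\end{proof}

\begin{proof}[End of the proof of Theorem \ref{vanish}]
Modify $\bar\kappa_0$ as in Corollary \ref{L1}. Locally on $S$, its restrictions to sections near $Z_h$ vary continuously as currents, and almost all are bounded by $\psi$. So its restriction to $Z_h$ is the locally integrable form obtained by pointwise restriction.

Regard forms as equivariant functions on the groups. The horizontal lift of $v\in T^{0,1}D_h=\bar x\wedge V^-_\CC$ is $\mathrm{Ad}(g_{-t})v$ in the frame $gg_t$. Also $\pi_ug_t=e^{-(a+1)t}\pi_u$. Hence, up to a constant factor,
\begin{equation}\label{formula}
\langle\kappa,\eta\rangle_{m_T}=\iint f(t-T)\,e^{-at}\,\big\langle\eta(g),\ \phi\,\Pi^{-1}\pi_u\circ\bar\kappa_0(gg_t)\circ\mathsf A_t\big\rangle\,dg\,dt,
\end{equation}
where $\mathsf A_t=e^{-t}\wedge^k\mathrm{Ad}(g_{-t})$ on $\wedge^kT^{0,1}D_h$. Only the direction $\bar x\wedge u$ is expanded. So $\mathsf A_t$ converges as $t\to\infty$, and its limit $\mathsf A$ factors through contraction with $u$.

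Suppose $a>0$. On the support of the integrand $\hgt\leq Ce^T$. By Lemma \ref{density}, \eqref{formula} is bounded by
$$Ce^{-aT}\int_{\hgt\leq Ce^T}\psi,$$
which tends to zero by dominated convergence.

Suppose $a=0$. Then $B=\cL^k\otimes(\wedge^kV^-\oplus\wedge^{k-1}V^-)$ as a representation of $K$. So $\phi=0$ unless $i=k$, and then $\phi\,\Pi^{-1}$ is a multiple of the first projection. Now $\psi$ is integrable. By Lemma \ref{density} we may replace $\bar\kappa_0$ by a continuous function with compact support, at the cost of an error which is small uniformly in $T$.

Let $N^-$ be the subgroup contracted by conjugation with $g_{-t}$. The product map $G_h^0\times\{g_t\}\times N^-\to G^0$ is a local diffeomorphism near $N^-=1$. Thickening the domain of integration along $N^-$, before translating by $g_T$, changes the integral by $o(1)$ and turns it into a matrix coefficient of $g_T$. By the Howe--Moore theorem, as in \cite{EM}, we may therefore replace $\bar\kappa_0$ in the limit by its mean over $\Gamma\backslash G^0$.

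The limit of \eqref{formula} is thus $\int\langle\eta(g),\xi\rangle\,dg$ for a fixed tensor $\xi\in\wedge^kV^-_\CC\otimes\wedge^kV^-_\CC$. This tensor is divisible by $u$ in both factors, because of $\pi_u$ and $\mathsf A$. So it is killed by the wedge product to $\wedge^{2k}V^-_\CC$, and so is its average over $\mathrm{SO}(b)$. The invariant tensors are spanned by the identity and, when $2k=b$, the Hodge star. The wedge product kills the first and not the second. The average is therefore a multiple of the identity, which corresponds to $\lambda^k$. Hence the limit is a multiple of $\int_Y\lambda^k\wedge\eta$, which is zero by \eqref{orth}.
\end{proof}

\section{The cohomological tautological conjecture}

\subsection{From Dolbeault to singular cohomology}
We keep the notation of \S\ref{Saverage}. On $H^*(Y)$ and $H_c^*(Y)$, the letter $F$ denotes Deligne's Hodge filtration.

\begin{lemma}\label{compact}
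For $r\geq2$, every class in $F^rH_c^{2r}(Y,\CC)$ is represented by a closed form in $F^r$ with compact support.
\end{lemma}
\begin{proof}
Let $q:\overline Y\to Y^{bb}$ be the map from a smooth projective toroidal compactification, with normal crossing boundary $D$, to the Baily--Borel compactification. Lan \cite[\S4.2]{La} proves that subcanonical extensions of automorphic bundles have no higher direct images under $q$. This applies to $\Omega^p_{\overline Y}(\log D)(-D)$. Let $\cK^p$ be its analytic direct image. Then $\cK^\bullet$ resolves the extension by zero of $\CC_Y$, and $F^rH_c^{2r}(Y,\CC)$ is the image of $H^{2r}(Y^{bb},\cK^{\geq r})$.

Let $\partial$ be the boundary of $Y^{bb}$. The sheaf-theoretic restriction $\cK^\bullet|_\partial$ is exact. So the obstruction to lifting a class to $H_c^{2r}(Y,\Omega_Y^{\geq r})$ lies in
$$H^{2r}(\partial,\cK^{\geq r}|_\partial)=H^{2r-1}(\partial,\cK^{<r}|_\partial).$$
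Since $\dim\partial\leq1$, it is covered by two affine open sets. These and their intersection have bases of Stein neighborhoods \cite{Si}. Hence $H^j(\partial,\cK^p|_\partial)=0$ for $j\geq2$. As $2r-1>r$, the obstruction group is zero.
\end{proof}

Let $Y^\circ\subset Y$ be the open set where $(x,\hat h)\in Z^\circ$.

\begin{proposition}\label{special}
Let $\kappa$ be a residue system of weight $k\leq b-2$ with $E=\mathrm{Sym}^aV_\CC$. The class of $(\kappa_0,h^a)$ on $Y^\circ$ is the restriction of the sum of a special class with complex coefficients and a class in $F^{k+1}H^{2k}(Y,\CC)$.
\end{proposition}
\begin{proof}
By \S\ref{Smod} we may assume $\kappa$ regular. The exponential map of the leaves at $\hat h$ identifies $p:Z_h\to D_h$ with the vector bundle $V^-$. The primitive vectors of the lines in $\Delta$ have bounded square, and their products with $h$ form a discrete set. So the walls with $\delta\not\perp h$ stay at a positive distance from the zero section.

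Let $\mathsf t$ be a Thom form, supported closer to the zero section than these walls, and invariant under $G_h$ up to the orientation character \cite{MQ}. It also vanishes on the walls with $\delta\perp h$: the reflection in $\delta$ fixes such a wall pointwise and changes the sign of $\mathsf t$. Therefore
$$\alpha=p_*\big(\mathsf t\wedge(\kappa_0,h^a)\big)$$
is a closed current on $Y$, whose class extends the given class on $Y^\circ$. Over $D_h$, pairing with $h^a$ kills $F^1E$. So $(\kappa_0,h^a)$ lies in $F^k$ on $Z_h$. As $h^a$ is flat, pairing with it and restricting forms induces a map $\phi:B\to\Lambda_k$.

Modulo $F^1$, the form $\mathsf t$ is vertical, because $\mathrm{SO}(2)$ acts trivially on $\HH$ and by a nontrivial character on $T^{0,1}D_h$. Let $m$ be the kernel $\mathsf t|_\HH\,\phi$, and put $r=b-k\geq2$.

Take a class in $F^rH_c^{2r}(Y,\CC)$ orthogonal to all special classes, and represent it by a form $\eta$ as in Lemma \ref{compact}. Its component $\eta^{r,r}$ is a test form. By Theorem \ref{vanish},
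$$\int_Y\alpha\wedge\eta=\pm\langle\kappa,\eta^{r,r}\rangle_m=0.$$
The proposition follows, since the annihilator of $F^rH_c^{2r}$ is $F^{k+1}H^{2k}$.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{main2}]
We may pass to a finite cover $\cF$ of $\cF_{\Sigma,h}$ whose monodromy lies in $\Gamma$. In the positive cone of every fiber, the walls stay at a uniform distance from $h$, as above. So every $h'\in\Sigma_\QQ$ close to $h$ is ample on all fibers. The powers $h'^a$ span $\mathrm{Sym}^a\Sigma_\QQ$. It therefore suffices to treat $\gamma=\pi_*(\widehat L^a\,\mathsf c(T_\pi))$, with $L$ a $\QQ$-line bundle of class $h'$.

The period map is an algebraic map from $\cF$ to the variety $Y^\circ$ attached to $h'$. By \eqref{compare} and Propositions \ref{system} and \ref{special}, there is a special class $\gamma'$ with complex coefficients such that $\gamma-\gamma'\in F^{k+1}H^{2k}(\cF,\CC)$. This difference is a complex combination of algebraic classes. It thus has type $(k,k)$ in the pure Hodge structure $W_{2k}H^{2k}(\cF)$, and so it is zero. Since $\gamma$ is rational, the coefficients may be taken rational.
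\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma$ be a $\kappa$-class of codimension $k$ on $\cF_{\Sigma,h}$. We must show that its pushforward lies in $\NL^*_{\rm hom}(\cF_h)$. This is clear if $k=0$. If $\gamma$ has dimension $\leq1$, it follows from Theorem \ref{BLMM} for $\cF_h$.

Otherwise $\dim\cF_{\Sigma,h}\geq3$ and $k\leq b-2$. By the projection formula, $\gamma$ is a sum of products of divisor classes with normalized $\kappa$-classes of codimension $\leq k$. The former are special by Theorem \ref{BLMM}, and the latter by Theorem \ref{main2}. So $\gamma$ is special, and so is its pushforward.
\end{proof}

\subsection{Further remarks}
The classification of automorphic representations enters only through Theorem \ref{BLMM}, and the proof of Theorem \ref{main2} does not use it. We do not treat $b_2\leq5$, where no hyperk\"ahler manifold is known. The limit in Section 6 is taken in cohomology, so our argument does not prove the equality $\NL^*(\cF_h)=\mathrm R^*(\cF_h)$ in the Chow ring, also conjectured in \cite{BL}.

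\end{document}
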